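\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,mathtools,amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\conj}{conj}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\singsupp}{sing\,supp}
\newcommand{\R}{\mathbb R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cP}{\mathcal P}
\newcommand{\tg}{\widetilde\gamma}
\newcommand{\tM}{\widetilde M}
\title[The shortest closed geodesic of a surface]{The spectrum of a closed surface determines the length of its shortest closed geodesic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
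\begin{abstract}
We prove that on every smooth closed surface the first positive singularity of the wave trace occurs exactly at the length of the shortest closed geodesic. This length is therefore a spectral invariant, with no assumption on curvature, on conjugate points, or on the number and degeneracy of closed geodesics. A sweepout argument shows that each shortest closed geodesic either has Morse index zero or is a mountain pass of index one. This confines their contributions to a localized trace to one half-plane, and we show that they cannot cancel. The dimension is sharp: we construct a metric on the three-sphere whose wave trace is smooth at the length of its shortest closed geodesics. In every dimension, the singularity is present if all shortest closed geodesics are local minima.
\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g)$ be a smooth closed connected Riemannian manifold of dimension $n$, and let
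\[
 0=\lambda_0<\lambda_1\le\lambda_2\le\cdots
\]
be the eigenvalues of its nonnegative Laplacian $\Delta$. They determine the wave trace, the tempered distribution
\[
 \cW_g(t)=\sum_{j\ge0}e^{-it\sqrt{\lambda_j}}.
\]
Chazarain \cite{Chazarain} and Duistermaat and Guillemin \cite{DG} proved that
\begin{equation}\label{eq:poisson}
 \singsupp\cW_g\cap(0,\infty)\subset\{\text{lengths of closed geodesics}\}.
\end{equation}
To recover a length from the spectrum, one has to know that it really produces a singularity. This is so for hyperbolic surfaces \cite{Huber} and for generic metrics \cite{CdV,DG}. It is also so in negative curvature, where it lets one pass from rigidity of the length spectrum to rigidity of the Laplace spectrum; see \cite{DDRO} for recent work.

For a general metric there are two obstacles. The closed geodesics of a given length may form a very irregular set, so that the trace has no asymptotic expansion. Moreover, a geodesic of Morse index $\sigma$ contributes with the phase $(-i)^\sigma$, so different geodesics may cancel. We refer to \cite{Zelditch} for a discussion. Partial cancellations have been constructed for convex billiards by Koval and Vig \cite{KV}, and noncancellation has been proved for special families, such as nearly circular domains \cite{HZ} and deformations of Liouville tori \cite{HKLV}.

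The most basic case concerns the length $\ell(g)$ of a shortest nonconstant closed geodesic, contractible or not. It is the quantity that governs Anderson's compactness theorem for isospectral three-manifolds \cite{Anderson}. Li, Wu and Zhou recently removed Anderson's lower bound on $\ell(g)$ by means of the following result.

\begin{theorem}[{Li--Wu--Zhou \cite[Theorem 4.1]{LWZ}}]\label{thm:LWZ}
If $n=3$ and $\ell(g)$ is less than the conjugate radius $\conj(g)$, then $\cW_g$ is singular at $\ell(g)$.
\end{theorem}

They state this for the sine trace, which has the same singular support on $(0,\infty)$. They also raise the questions whether $\ell(g)$ is a spectral invariant, and whether the wave trace can be smooth at $\ell(g)$. Our main result settles both questions for surfaces.

\begin{theorem}\label{thm:main}
For every smooth closed connected surface $(M,g)$, orientable or not,
\[
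 \ell(g)=\min\bigl(\singsupp\cW_g\cap(0,\infty)\bigr).
\]
Consequently, isospectral closed surfaces have shortest closed geodesics of the same length.
\end{theorem}

To our knowledge, it was not previously known that the wave trace of every smooth closed surface has any singularity besides $t=0$. The theorem is false in the next dimension, which answers the second question there.

\begin{theorem}\label{thm:example}
There are a smooth metric $g$ on $S^3$ and $\eta>0$ such that $\cW_g$ is smooth on $(0,\ell(g)+\eta)$.
\end{theorem}

Thus the hypothesis of Theorem~\ref{thm:LWZ} cannot be dropped. It can, however, be weakened, and in every dimension.

\begin{theorem}\label{thm:minima}
Let $n\ge2$. If every closed geodesic of length $\ell(g)$ is a local minimum of the energy on the free loop space, then $\cW_g$ is singular at $\ell(g)$.
\end{theorem}

This applies whenever all shortest closed geodesics are noncontractible. It also applies when $\ell(g)<\conj(g)$. In that case a loop close to a shortest closed geodesic is at least as long as a geodesic loop with the same base point, and all geodesic loops have length at least $2\inj(g)=\ell(g)$.

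These results concern only the first singularity. They do not extend the compactness theorem of \cite{LWZ} to dimensions $n\ge4$. Nor does Theorem~\ref{thm:example} produce isospectral three-manifolds with different values of $\ell$.

The proof of Theorem~\ref{thm:main} has three steps. The first is geometric. We show that a shortest closed geodesic on a surface has index at most one. If its index is one, the energy cannot decrease in any of its degenerate directions. Otherwise one could sweep out the universal cover by cycles shorter than $\ell(g)$. The sweepouts are built from the regions cut out by the geodesic, following Croke \cite{Croke} and Calabi and Cao \cite{CC}. For related index bounds on min-max geodesics, see \cite{MSS}.

In the second step we write a localized trace of the Schr\"odinger group as an oscillatory integral over closed broken geodesics. This representation goes back to Colin de Verdi\`ere \cite{CdV}. Its principal amplitude is nonnegative, and it remains valid beyond the conjugate radius.

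In the third step we take a Laplace transform in the frequency. By the first step, the principal contributions all lie in the closed lower half-plane, however degenerate the critical set is. Comparing real and imaginary parts then shows that their sum is unbounded. This plays the role that Soga's theorem on one-dimensional oscillatory integrals \cite{Soga} plays in \cite{HZ}, but it allows different indices and two degenerate directions.

Section~\ref{sec:index} contains the geometric step, and Section~\ref{sec:trace} constructs the localized trace. Section~\ref{sec:main} proves Theorems~\ref{thm:main} and~\ref{thm:minima}. Section~\ref{sec:example} proves Theorem~\ref{thm:example}.

\section{Sweepouts and the inequality \texorpdfstring{$\ind\le1$}{ind <= 1}}\label{sec:index}

Write $\ell=\ell(g)$ and fix an integer $N$ with $4\ell/N<\inj(g)$. With indices taken modulo $N$, set
\[
 \cP=\{x\in M^N:d(x_j,x_{j+1})<\inj(g)\ \text{for all }j\},\qquad
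 E(x)=\frac N2\sum_{j=1}^Nd(x_j,x_{j+1})^2 .
\]
A point $x\in\cP$ defines a closed broken geodesic of energy $E(x)$ and of length at most $\sqrt{2E(x)}$. The nonconstant critical points of $E$ are closed geodesics with equally spaced vertices. The index and nullity of $E$ at such a point equal those of the energy on the loop space \cite{Milnor,Klingenberg}. One null direction comes from sliding the vertices along the geodesic, and the others are the periodic normal Jacobi fields.

Put $E_0=\ell^2/2$. Let $K$ be the compact set of critical points with $E=E_0$.

\begin{theorem}\label{thm:normal}
Let $n=2$ and $x^0\in K$. There are coordinates $(s,u,v)\in\R\times\R^{d}\times\R^{2N-1-d}$ centred at $x^0$ in which
\begin{equation}\label{eq:normal}
 E=E_0+f(s,u)+q(v).
\end{equation}
Here $f$ is smooth, $q$ is a nondegenerate quadratic form of index $\sigma$, and one of the following holds:
\begin{enumerate}
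\item[(I)] $\sigma=0$ and $d=1$;
\item[(II)] $\sigma=0$, $d=2$ and $f\ge0$;
\item[(III)] $\sigma=1$, $d=2$ and $f\ge0$.
\end{enumerate}
Moreover, there is a smooth curve $u(s)$ with $u(0)=0$ such that
\begin{equation}\label{eq:quadratic}
 |f(s,u)|\le C|u-u(s)|^2 .
\end{equation}
\end{theorem}

We use two known facts.

\smallskip
\noindent(B) \emph{Birkhoff's shortening process} \cite[Section 2]{Croke}. Let $D$ be a complete surface with piecewise geodesic boundary and interior angles at most $\pi$. The process deforms a closed broken geodesic within $D$ without increasing its length. If the iterates stay in a compact set, then either they shrink to a point, or a subsequence converges to a nonconstant closed geodesic.

\smallskip
\noindent(M) \emph{Min-max for one-cycles.} A sweepout of a Riemannian two-sphere is a path of mod $2$ one-cycles that begins and ends at zero and sweeps out the fundamental class. It must be continuous in the flat topology, with no concentration of mass. The infimum over sweepouts of the largest length is positive, and it is a sum of lengths of closed geodesics. This is \cite[Theorem 1.2]{CM} with $p=1$; see also \cite{CC}.

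\smallskip
The paths below consist of boundedly many piecewise smooth arcs that move continuously. They therefore satisfy the regularity conditions in (M).

\begin{lemma}\label{lem:pass}
Let $n=2$, and let $\gamma$ be a closed geodesic of length $\ell$ and positive index. Then the universal cover $\tM$ is a sphere, and $\gamma$ lifts to a simple closed geodesic $\tg$.

Let $\mathcal A$ be an annular neighbourhood of $\tg$. Let $c_+$ and $c_-$ be closed broken geodesics in $\mathcal A$ that are homotopic to $\tg$ in $\mathcal A$ and lie on opposite sides of $\tg$. Then every path of closed broken geodesics in $\mathcal A$ from $c_+$ to $c_-$, with a bounded number of vertices, contains a curve of length at least $\ell$.
\end{lemma}

\begin{proof}
\emph{Step 1. The faces.} The geodesic $\gamma$ does not minimize length in its free homotopy class. If it were noncontractible, the minimizer would be a shorter closed geodesic. Hence $\gamma$ lifts to a closed geodesic $\tg$ in $\tM$, which is a plane or a sphere. No closed geodesic of $\tM$ is shorter than $\ell$. In particular, $\tg$ is primitive, and its self-intersections are transverse and finite in number.

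Let $\psi>0$ be the first eigenfunction of the Jacobi operator of $\tg$, and let $\nu$ be a unit normal. The first eigenvalue is negative. Hence the curves $\gamma_\varepsilon=\exp(\varepsilon\psi\nu)$ are shorter than $\ell$ for small $\varepsilon\ne0$.

Call the metric completion of a component of $\tM\setminus\tg$ a \emph{face}. Colour the faces black and white according to the parity of their crossing number with $\tg$ from a fixed face. Every edge of $\tg$ separates faces of different colours, so the boundary of a face has length at most $\ell$. If $\tg$ is not simple, every face has a corner, and all corners have angle less than $\pi$. The compact faces are discs. By (B), a closed broken geodesic of length less than $\ell$ in a compact face can be contracted within that face without increasing its length.

\emph{Step 2. The cover is a sphere.} Suppose that $\tM$ is a plane. The unbounded face contains a closed broken geodesic of length less than $\ell$ that is homotopic to its boundary. To obtain one, cut a corner if $\tg$ is not simple, and inscribe a polygon in the outer $\gamma_\varepsilon$ if it is simple.

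Apply (B) in this face. All iterates have nonzero winding number about a fixed point of a bounded face. By cocompactness, every loop of length at most $\ell$ in $\tM$ is contractible within a uniformly bounded distance of itself. The iterates therefore stay in a compact set. They cannot shrink to a point, so we obtain a closed geodesic shorter than $\ell$. This is a contradiction.

\emph{Step 3. The lift is simple.} Suppose that it is not. Around the self-intersection points choose disjoint small convex balls $B$, each meeting $\tg$ in $k\ge2$ diameters and nothing else. In each ball, replace the diameters by the $k$ chords spanning the black sectors. This gives a cycle $\beta_b$, consisting of one closed curve in each black face. Define $\beta_w$ in the same way, using the white sectors. Both cycles have length at most $\ell-c$ for some $c>0$. By Step 1, each can be contracted to zero within the faces of its colour, through cycles of length at most $\ell-c$.

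It remains to join $\beta_b$ to $\beta_w$. Take $\varepsilon$ small, and replace each arc of $\gamma_\varepsilon$ in a ball $B$ by the geodesic chord with the same endpoints. The resulting curve $\gamma'$ is shorter than $\ell$. In each ball the chords cross pairwise. They therefore cut it into convex cells, each meeting $\partial B$ in at most one arc. Colour these cells by parity, in agreement with the colours of the faces.

Inside $B$, the cycle $\gamma'$ is the sum of the geodesic sides of the black cells. Shrink each interior black cell to a point by successively cutting its corners. For each black cell that meets $\partial B$ in an arc, cut corners until its geodesic sides have become the chord joining the endpoints of that arc. These operations do not increase the length. They end at a cycle whose arcs are $C^1$-close to those of $\beta_b$. If $\varepsilon$ is small, this cycle can be joined to $\beta_b$ through cycles of length at most $\ell-c/2$. Using the white cells instead, we join $\gamma'$ to $\beta_w$.

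We now have a path
\[
 0\longrightarrow\beta_b\longrightarrow\gamma'\longrightarrow\beta_w\longrightarrow0
\]
whose largest length is less than $\ell$. Its middle part lies in a thin neighbourhood of the union of $\tg$ and the balls. This neighbourhood and the faces have no second homology. Hence the first and last parts sweep out the faces with their corners removed, and the middle part sweeps out those corners. The path is a sweepout, contrary to (M).

\emph{Step 4. The mountain pass.} Suppose that $c_+$ and $c_-$ are joined in $\mathcal A$ through curves shorter than $\ell$. By Step 1, each $c_\pm$ contracts in its own face through curves shorter than $\ell$. The three paths together form a sweepout, again contrary to (M).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:normal}]
Let $\gamma$ be the geodesic defined by $x^0$, and let $\sigma$ be its index. Let $s$ be the Fermi coordinate of the vertex $x_1$ along $\gamma$. The slice $\{s=0\}$ is transverse to the sliding direction. On this slice the Hessian of $E$ therefore has index $\sigma$, and its nullity $\nu_0$ is the dimension of the space of periodic normal Jacobi fields. In particular, $\nu_0\le2$.

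Put $d=1$ if $\sigma=0$ and $\nu_0\le1$, and put $d=2$ otherwise. In the tangent space of the slice, choose a subspace $V$ of codimension $d$ on which the Hessian is nondegenerate of index $\sigma$. If $\sigma\ge1$, we require $V$ to contain the vector $e$ that displaces the vertices by $\psi\nu$. This is possible because the Hessian at $e$ is at most the index form of $\psi\nu$, which is negative.

The Morse lemma with parameters $(s,u)$ gives \eqref{eq:normal}, by a change of variables whose differential at $x^0$ is the identity on $V$. The circle of critical points through $x^0$ has the form $(s,u(s),0)$. Both $f$ and $\partial_uf$ vanish along it, which proves \eqref{eq:quadratic}.

Suppose that $\sigma=0$ and $\nu_0=2$. The lowest periodic eigenvalue of a scalar Hill operator is simple, so $\gamma$ must be one-sided. Then all nearby loops are noncontractible and have length at least $\ell$. Hence $f\ge0$, and we are in case (II).

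Suppose now that $\sigma\ge1$. Shrink the chart so that the lifts of its polygons lie in an annulus $\mathcal A$ as in Lemma~\ref{lem:pass}. Consider the polygons $c_\pm=(0,0,\pm\varepsilon e)$. Their normal displacement is $\pm\varepsilon Y+O(\varepsilon^2)$, where $Y$ is the broken Jacobi field that agrees with $\psi$ at the vertices. The segments have no conjugate points, so $Y>0$. Fix $\varepsilon$ so small that $c_+$ and $c_-$ lie on opposite sides of $\tg$. By the lemma, they cannot be joined within the chart through points with $E<E_0$.

If $\sigma\ge2$, an arc in a negative plane of $q$ would join them. Hence $\sigma=1$. Restrict $(s,u)$ to a ball on which $|f|<|q(\varepsilon e)|$, and suppose that $f(s_1,u_1)<0$ at some point of this ball. Keeping $v=\varepsilon e$, move from $(0,0)$ to $(s_1,u_1)$. Then move $v$ linearly to $-\varepsilon e$, and return to $(0,0)$. This joins $c_+$ to $c_-$ with $E<E_0$ throughout, which is impossible. Thus $f\ge0$, and we are in case (III).
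\end{proof}

\section{Construction of the localized trace}\label{sec:trace}

In this section $n$ is arbitrary. For a real function $\chi\in C_c^\infty((\ell/2,2\ell))$ and $0<h\le1$, define
\[
 U_h=\chi(h\sqrt\Delta)\,e^{-ih\Delta/(2N)},\qquad
 I(h)=\Tr U_h^N=\sum_j\chi(h\sqrt{\lambda_j})^Ne^{-ih\lambda_j/2}.
\]

\begin{lemma}\label{lem:decay}
If $\cW_g$ is smooth near $\supp\chi$, then $I(h)=O(h^\infty)$.
\end{lemma}

\begin{proof}
We have $I(h)=\langle\cW_g,k_h\rangle$, where
\[
 k_h(t)=\frac1{2\pi h}\int\chi(p)^Ne^{i(tp-p^2/2)/h}\,dp .
\]
Let $\zeta$ be a cutoff that equals one near $\supp\chi$ and is supported where $\cW_g$ is smooth. Integration by parts shows that $(1-\zeta)k_h=O(h^\infty)$ in the Schwartz space. The Fourier transform of $\zeta\cW_g$ decreases rapidly, while that of $k_h$ is bounded and supported at frequencies comparable to $1/h$. Hence $\langle\zeta\cW_g,k_h\rangle=O(h^\infty)$ as well.
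\end{proof}

\begin{proposition}\label{prop:integral}
We have
\begin{equation}\label{eq:integral}
 I(h)=\Bigl(\frac N{2\pi ih}\Bigr)^{nN/2}\int_{\cP}e^{iE(x)/h}a(x;h)\,dx+O(h^\infty),
 \qquad a\sim\sum_{k\ge0}(ih)^ka_k .
\end{equation}
The functions $a_k$ are real and smooth. They and $a$ are supported where $Nd(x_j,x_{j+1})\in\supp\chi$ for all $j$. The function $a_0$ is a positive smooth multiple of $\prod_j\chi(Nd(x_j,x_{j+1}))$. If $\chi$ is the fourth power of a smooth function, then $|a_1|\le Ca_0^{1/2}$.
\end{proposition}

\begin{proof}
Write $U_h=G(\Delta)$, and express it as an integral of $\cos(t\sqrt\Delta)$ against the Fourier transform of $\omega\mapsto G(\omega^2)$. As in the preceding proof, the times $|t|\ge3\ell/N$ contribute $O(h^\infty)$. The remaining times are less than $\inj(g)$, so we may insert Hadamard's parametrix \cite[Chapter 2]{Sogge}. This gives
\[
 U_h(x,y)\sim\sum_{k\ge0}\frac{(-1)^k\Theta_k(x,y)}{(2\pi)^n}
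 \int_{\R^n}e^{iz\cdot\xi}G^{(k)}(|\xi|^2)\,d\xi,\qquad |z|=d(x,y).
\]
Here the $\Theta_k$ are the real Hadamard coefficients, and $\Theta_0>0$. The remainder of a long parametrix is as differentiable as we wish. It contributes an arbitrarily high power of $h$, because $G(\omega^2)$ is supported where $|\omega|$ is comparable to $1/h$.

Put $p=h\xi$. Then $G^{(k)}(|\xi|^2)$ is $e^{-i|p|^2/(2Nh)}(ih)^k$ times a polynomial in $ih$ whose coefficients are real functions of $p$. The phase $z\cdot p-|p|^2/(2N)$ is quadratic, with critical point $p=Nz$. Stationary phase gives, modulo $O(h^\infty)$ in $C^\infty$,
\begin{equation}\label{eq:kernel}
 U_h(x,y)=\Bigl(\frac N{2\pi ih}\Bigr)^{n/2}e^{iNd(x,y)^2/(2h)}\,b(x,y;h),\qquad
 b\sim\sum_{k\ge0}(ih)^kb_k .
\end{equation}
The $b_k$ are real, and $b_0=\Theta_0\,\chi(Nd)$. The term $b_1$ is a combination of $\chi$, $\chi'$ and $\chi''$ evaluated at $Nd$, with smooth coefficients.

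Multiplying $N$ such kernels and integrating gives \eqref{eq:integral}. If $\chi$ is a fourth power, then $|\chi|+|\chi'|+|\chi''|\le C\chi^{1/2}$, and the last assertion follows.
\end{proof}

The critical points of $E$ in the support of $a$ are closed geodesics with length in $\supp\chi$. By compactness, they lie in any prescribed neighbourhood of $K$ once $\supp\chi$ is close enough to $\{\ell\}$. The integrand of \eqref{eq:integral} may then be multiplied by any cutoff equal to one on that neighbourhood. By nonstationary phase, the error is $O(h^\infty)$.

\section{The proof of the Main Theorem}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:poisson}, the wave trace is smooth on $(0,\ell)$. Suppose that it is also smooth near $\ell$.

Cover $K$ by finitely many charts from Theorem~\ref{thm:normal}, with centres $x^\alpha\in K$. Choose smooth functions $\varphi_\alpha\ge0$, compactly supported in these charts, such that $\varphi_\alpha(x^\alpha)>0$ and $\sum_\alpha\varphi_\alpha^4=1$ near $K$. Then choose $\chi$ to be a fourth power, equal to one near $\ell$, with sufficiently small support. Lemma~\ref{lem:decay} gives $I(h)=O(h^\infty)$, and we may insert $\sum_\alpha\varphi_\alpha^4$ in \eqref{eq:integral}.

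Write $\lambda=1/h$ and
\[
 J(\lambda)=e^{i\pi/4}\lambda^{-1/2}e^{-i\lambda E_0}I(1/\lambda).
\]
In each chart, apply stationary phase in $v$. The form $q$ has $2N-1-d$ variables and index $\sigma$. We obtain
\begin{equation}\label{eq:J}
 J(\lambda)=\sum_\alpha(-i)^{\sigma}e^{-i\pi d/4}\lambda^{d/2}
 \int e^{i\lambda f}\bigl(A+\lambda^{-1}B\bigr)\,ds\,du+O(\lambda^{-1}),
\end{equation}
where $\sigma,d,f,A,B$ depend on $\alpha$. The functions $A$ and $B$ are smooth and compactly supported, and
\begin{equation}\label{eq:AB}
 A\ge0,\qquad A(0,0)>0,\qquad |B|\le CA^{1/2}.
\end{equation}
To see the last inequality, note that the product of $\varphi_\alpha^4a_0$ and the Jacobian of the chart is the fourth power of a smooth function. The function $A$ is a positive multiple of this product at $v=0$. The function $B$ involves only its second derivatives in $v$ and the term $\varphi_\alpha^4a_1$.

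Since $J$ decreases rapidly, the function
\[
 F(y)=\int_1^\infty e^{-y\lambda}J(\lambda)\,\frac{d\lambda}\lambda
\]
is bounded for $0<y<1/2$. We compute it from \eqref{eq:J}. With the principal branch,
\[
 e^{-i\pi d/4}\int_0^\infty e^{-\lambda(y-if)}\lambda^{d/2-1}\,d\lambda
 =\Gamma(d/2)\,(f+iy)^{-d/2},
\]
and the integral over $(0,1)$ is bounded. The $B$-term is bounded when $d=1$. When $d=2$, we use
\[
 \Bigl|\int_1^\infty e^{-\lambda(y-if)}\frac{d\lambda}\lambda\Bigr|
 \le C\bigl(1+\bigl|\log|f+iy|\bigr|\bigr).
\]
Let $\int_{\rm I}$, $\int_{\rm II}$ and $\int_{\rm III}$ denote integration in $(s,u)$, summed over the charts of the indicated type. Define
\[
 F_{\rm I}=\sqrt\pi\int_{\rm I}\frac A{(f+iy)^{1/2}},\qquad
 F_{\rm II}=\int_{\rm II}\frac A{f+iy},\qquad
 F_{\rm III}=-i\int_{\rm III}\frac A{f+iy}.
\]
The boundedness of $F$ and \eqref{eq:AB} give
\begin{equation}\label{eq:balance}
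 |F_{\rm I}+F_{\rm II}+F_{\rm III}|
 \le C+C\int_{\rm II,\,III}A^{1/2}\bigl|\log|f+iy|\bigr|.
\end{equation}

Recall that $f\ge0$ in the charts of types (II) and (III). The integrands of $F_{\rm I}$ and $F_{\rm II}$ therefore have arguments in $[-\pi/2,0]$, and that of $F_{\rm III}$ has argument in $[-\pi,-\pi/2]$. In particular, all three terms have nonpositive imaginary part. We shall use the formulas
\begin{equation}\label{eq:parts}
\begin{gathered}
 -\operatorname{Im}F_{\rm II}=\int_{\rm II}\frac{Ay}{f^2+y^2},\qquad
 -\operatorname{Re}F_{\rm III}=\int_{\rm III}\frac{Ay}{f^2+y^2},\\
 -\operatorname{Im}F_{\rm III}=\int_{\rm III}\frac{Af}{f^2+y^2}.
\end{gathered}
\end{equation}

\emph{The right side of \eqref{eq:balance} is bounded.} Let $m_{\rm II}(y)$ and $m_{\rm III}(y)$ be the integrals of $A$ over $\{f\le y\}$ in the charts of the two types. The right side of \eqref{eq:balance} is at most $C\log(1/y)$. Taking imaginary parts, we find
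\[
 \frac{m_{\rm II}(y)}{2y}\le-\operatorname{Im}F_{\rm II}\le C\log(1/y).
\]
Summing over the dyadic ranges of $f$ gives $|F_{\rm II}|\le C\log^2(1/y)$. Clearly $|F_{\rm I}|\le Cy^{-1/2}$. Hence \eqref{eq:balance} implies $|F_{\rm III}|\le Cy^{-1/2}$, and \eqref{eq:parts} gives $m_{\rm III}(y)\le Cy^{1/2}$.

Both $m_{\rm II}(y)$ and $m_{\rm III}(y)$ are thus $O(y^{1/2})$. It follows that $f>0$ almost everywhere on $\{A>0\}$ in these charts, and that $\int_{\rm II,\,III}A\log^2f<\infty$. Since $|\log|f+iy||\le C+|\log f|$, the Cauchy--Schwarz inequality improves \eqref{eq:balance} to
\begin{equation}\label{eq:bounded}
 F_{\rm I}+F_{\rm II}+F_{\rm III}=O(1)\qquad(y\to0).
\end{equation}

\emph{There are no charts of type \textup{(III)}.} The imaginary parts in \eqref{eq:bounded} have the same sign, so each is bounded. By \eqref{eq:parts} and monotone convergence, $\int_{\rm III}A/f<\infty$. On the other hand, in every chart \eqref{eq:quadratic} and $A(0,0)>0$ give
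\begin{equation}\label{eq:diverge}
 \int\frac{A}{|f|^{d/2}}\,ds\,du\ge c\int\frac A{|u-u(s)|^{d}}\,ds\,du=\infty,
\end{equation}
because $u$ ranges over $\R^d$. So no chart has type (III).

\emph{There are no other charts either.} The remaining integrands lie in the closed fourth quadrant, where $|z|\le\operatorname{Re}z-\operatorname{Im}z$. Thus \eqref{eq:bounded} gives
\[
 \int_{\rm I}\frac A{|f+iy|^{1/2}}+\int_{\rm II}\frac A{|f+iy|}\le C.
\]
Letting $y\to0$, we contradict \eqref{eq:diverge} unless there are no charts at all. But $K$ is nonempty, since every closed manifold has a shortest closed geodesic. This contradiction proves the theorem.
\end{proof}

The next proof carries the onset argument of \cite{LWZ} over to the space $\cP$.

\begin{proof}[Proof of Theorem~\ref{thm:minima}]
By hypothesis, $E\ge E_0$ on an open neighbourhood of $K$. The points of this neighbourhood where $E=E_0$ are critical, so they belong to $K$. Choose a cutoff $\varphi\ge0$ that is supported in this neighbourhood and equals one near $K$. Suppose that $\cW_g$ is smooth near $\ell$. Choose $\chi\ge0$ equal to one near $\ell$, with sufficiently small support.

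Let $\mu_k$ be the pushforward of $\varphi a_k\,dx$ under $E-E_0$. These are real measures with compact support in $[0,\infty)$, and $\mu_0\ge0$. For small $t$, the set $\{E\le E_0+t\}\cap\supp\varphi$ lies close to $K$, where $a_0$ is bounded below. Also, $E-E_0$ vanishes to second order at each point of $K$. Hence
\begin{equation}\label{eq:mass}
 |\mu_k|([0,t])\le C_k\mu_0([0,t]),\qquad \mu_0([0,t])\ge ct^{nN/2}.
\end{equation}

Fix an integer $m>nN/2+2$. Let $T=\sum_{k<m}\partial^{-k}\mu_k$, where the primitives vanish for $t<0$. Away from $\lambda=0$, its Fourier transform is
\[
 \sum_{k<m}(i/\lambda)^k\int e^{i\lambda t}\,d\mu_k(t).
\]
By Lemma~\ref{lem:decay} and \eqref{eq:integral}, this is $O(\lambda^{-m})$ as $\lambda\to+\infty$. Since $T$ is real, the same bound holds as $\lambda\to-\infty$. Thus $T$ is a $C^{m-2}$ function that vanishes for $t<0$, and $T([0,t])=O(t^{m-1})$. However, \eqref{eq:mass} gives
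\[
 T([0,t])\ge(1-Ct)\,\mu_0([0,t])\ge\tfrac c2\,t^{nN/2}
\]
for small $t$. This is a contradiction.
\end{proof}

\section{An example in dimension three}\label{sec:example}

In dimension three, shortest closed geodesics of indices zero and two can coexist, and their phases are opposite. We first match their principal amplitudes, and then correct the jets of the metric along one of them. Adjusting jets to cancel wave invariants is also the idea behind the billiards of \cite{KV}.

Let $\kappa>0$ satisfy $\sinh(\pi\kappa)=\sin(\pi/4)$. On $S^3$ consider
\[
 g_0=dr^2+\alpha(r)^2d\theta^2+\beta(r)^2d\phi^2,\qquad
 0\le r\le D,\quad\theta,\phi\in\R/2\pi\mathbb Z,
\]
where $D>6$. Write $\rho=D-r$. We choose the smooth functions $\alpha$ and $\beta$ so that
\begin{itemize}
\item $\alpha=\cos(r/4)$ and $\beta=4\sin(r/4)$ for $0\le r\le6$;
\item $\alpha=\rho$ and $\beta=\cosh(\kappa\rho)$ near $r=D$;
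\item $\alpha'<0$ on $(0,D]$, and $\beta>1$ on $[2,D)$.
\end{itemize}
The metric is smooth. The circles $C_0=\{r=D\}$ and $C_2=\{r=0\}$ are closed geodesics of length $2\pi$.

\begin{lemma}\label{lem:two}
The only closed geodesics of $g_0$ of length at most $2\pi$ are $C_0$ and $C_2$. They are nondegenerate, of indices $0$ and $2$ respectively. Their linear Poincar\'e maps both satisfy $|\det(1-P)|=4$.
\end{lemma}

\begin{proof}
A closed geodesic that meets both $\{r\le2\}$ and $\{r\ge6\}$ has length at least $8$.

On $\{r\le6\}$ the metric is locally that of a round sphere of radius $4$, and $z=\sin(r/4)e^{i\phi}$ is a linear coordinate. Thus $z''=-z/16$ along unit-speed geodesics. A closed geodesic in this region either has $z\equiv0$, and covers $C_2$, or has length at least $8\pi$.

On $\{r\ge2\}$ the quantity $\beta^2\phi'$ is constant along geodesics. If it is nonzero, then $\phi$ winds at least once. The length is then at least $2\pi$, with equality only for $C_0$. If it is zero, the geodesic lies in a disc $\{\phi=\mathrm{const}\}$. There $\rho^2$ is strictly convex, because $\alpha'<0$, so the geodesic is not closed.

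Both circles have trivial normal holonomy. The Jacobi equation is $Y''=\kappa^2Y$ along $C_0$ and $Y''=-Y/16$ along $C_2$, with $Y\in\R^2$. This gives the indices and the nondegeneracy. The two determinants are $(4\sinh^2\pi\kappa)^2$ and $(4\sin^2(\pi/4))^2$, and both equal $4$.
\end{proof}

Let $\mathcal U$ be the convex set of metrics $g_0+p(\rho^2)\rho^4d\phi^2$, where $p$ is smooth and supported in a fixed small neighbourhood of $0$, and the perturbation has $C^3$ norm less than $\delta$. The circles $C_0$ and $C_2$ keep their lengths and Jacobi equations. By compactness and nondegeneracy, there are $\delta,\eta>0$ such that no metric in $\mathcal U$ has any other closed geodesic of length at most $2\pi+\eta$.

Take $\chi$ equal to one near $\ell=2\pi$ and supported in $(\ell-\eta,\ell+\eta)$, with $\eta<1$. For $g\in\mathcal U$, the critical set in \eqref{eq:integral} consists of four circles, two for each geodesic. The Hessian is nondegenerate in the normal directions. Stationary phase gives
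\begin{equation}\label{eq:ck}
 I(h)\sim(ih)^{-1/2}e^{iE_0/h}\sum_{k\ge0}c_k(g)(ih)^k .
\end{equation}
The $c_k(g)$ are real, because the $a_k$ are real and both indices are even.

By \cite{Chazarain,DG}, near $\ell$ and modulo a smooth function,
\[
 \cW_g(t)=\int_0^\infty e^{-i\lambda(t-\ell)}w(\lambda)\,d\lambda,
\]
where $w$ is a classical symbol of order zero. Its leading coefficient is a multiple of
\[
 \sum_\gamma(-i)^{\ind\gamma}\,|\det(1-P_\gamma)|^{-1/2},
\]
which vanishes by Lemma~\ref{lem:two}. Moreover,
\[
 I(h)=\int\chi(h\lambda)^Ne^{i\lambda\ell-ih\lambda^2/2}w(\lambda)\,d\lambda+O(h^\infty).
\]
By stationary phase at $\lambda=\ell/h$, the first nonzero term of $w$ produces a nonzero term of the same rank in \eqref{eq:ck}. Consequently $c_0(g)=0$ on $\mathcal U$, and $\cW_g$ is smooth near $\ell$ if all $c_k(g)$ vanish.

\begin{lemma}\label{lem:jet}
For each $k\ge1$ there is a real number $\omega_k\ne0$ with the following property. If $g$ and $g'=g+p(\rho^2)\rho^{2k+2}d\phi^2$ belong to $\mathcal U$, then
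\[
 c_j(g')=c_j(g)\quad(j<k),\qquad c_k(g')=c_k(g)+\omega_k\,p(0).
\]
\end{lemma}

\begin{proof}
Put $Q=p(\rho^2)\rho^{2k+2}$, and differentiate along $g+\tau Q\,d\phi^2$ for $0\le\tau\le1$. All expansions below are uniform in $\tau$. We have
\[
 \partial_\tau I=-\frac{ih}2\Tr(\dot\Delta\,U_h^N)+O(h^\infty).
\]
Indeed, the term containing $\chi'$ is an oscillatory integral like \eqref{eq:integral} with no critical point on its support. The operator $\dot\Delta$ is supported near $C_0$. It equals $g_{\phi\phi}^{-2}Q\,\partial_\phi^2$ plus a vector field whose coefficients are $O(\rho^{2k+1})$.

Apply $\dot\Delta$ to the first kernel \eqref{eq:kernel} in the product. Let $\xi$ denote normal coordinates in $\cP$ to a critical circle belonging to $C_0$. On that circle $g_{\phi\phi}=1$, and the $\phi$-derivative of the phase of the kernel is $\pm\ell$. Thus $\partial_\tau I$ is given by \eqref{eq:integral} with an amplitude that, near this circle, equals
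\[
 \frac{i\ell^2}{2h}\,p(0)\,\rho(x_1)^{2k+2}a_0+h^{-1}O(|\xi|^{2k+3})+O(|\xi|^{2k+1}).
\]
By stationary phase, the last two terms contribute only to the coefficients $c_j$ with $j>k$.

The normal Hessian of $E$ is positive definite, since $C_0$ is nondegenerate of index zero. To leading order, $\rho(x_1)^2$ is a nonzero nonnegative quadratic form in $\xi$. The Gaussian moment of its $(k+1)$st power is therefore a positive multiple of $(ih)^{k+1}$. Hence the first term contributes nothing to $c_j$ for $j<k$, and it contributes a nonzero multiple of $p(0)$ to $c_k$. The two orientations of $C_0$ contribute with the same sign. The multiple depends only on $k$ and on the two-jet of the metric along $C_0$, which is the same throughout $\mathcal U$. Integration in $\tau$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Fix $\zeta\in C_c^\infty(\R)$ equal to one near $0$. For $k\ge1$ define inductively
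\[
 g_k=g_{k-1}-\frac{c_k(g_{k-1})}{\omega_k}\,\zeta(\rho^2/\varepsilon_k^2)\,\rho^{2k+2}d\phi^2 .
\]
The $C^{2k+1}$ norm of the correction tends to zero with $\varepsilon_k$. Choose $\varepsilon_k$ so small that this norm is at most $2^{-k-1}\delta$ and the correction is supported in the fixed neighbourhood of $C_0$. Then $g_k\in\mathcal U$, and Lemma~\ref{lem:jet} gives $c_j(g_k)=0$ for $j\le k$.

The metrics $g_k$ converge in $C^\infty$ to a metric $g\in\mathcal U$. The difference $g-g_k$ has the form $p(\rho^2)\rho^{2k+4}d\phi^2$, so Lemma~\ref{lem:jet} gives $c_k(g)=c_k(g_k)=0$ for every $k$. Hence $\cW_g$ is smooth near $\ell(g)=2\pi$. By \eqref{eq:poisson}, it is smooth on $(0,2\pi+\eta)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Anderson} M.~T. Anderson, \emph{Remarks on the compactness of isospectral sets in low dimensions}, Duke Math. J. \textbf{63} (1991), 699--711.

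\bibitem{CC} E.~Calabi and J.~Cao, \emph{Simple closed geodesics on convex surfaces}, J. Differential Geom. \textbf{36} (1992), 517--549.

\bibitem{Chazarain} J.~Chazarain, \emph{Formule de Poisson pour les vari\'et\'es riemanniennes}, Invent. Math. \textbf{24} (1974), 65--82.

\bibitem{CM} O.~Chodosh and C.~Mantoulidis, \emph{The $p$-widths of a surface}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{137} (2023), 245--342.

\bibitem{CdV} Y.~Colin de Verdi\`ere, \emph{Spectre du laplacien et longueurs des g\'eod\'esiques p\'eriodiques I, II}, Compositio Math. \textbf{27} (1973), 83--106, 159--184.

\bibitem{Croke} C.~B. Croke, \emph{Area and the length of the shortest closed geodesic}, J. Differential Geom. \textbf{27} (1988), 1--21.

\bibitem{DDRO} J.~DeWitt, S.~Durham, J.~Marshall Reber and T.~A. O'Hare, \emph{A finite Livshits theorem and local length spectrum rigidity}, arXiv:2609.23762.

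\bibitem{DG} J.~J. Duistermaat and V.~W. Guillemin, \emph{The spectrum of positive elliptic operators and periodic bicharacteristics}, Invent. Math. \textbf{29} (1975), 39--79.

\bibitem{HKLV} J.~Henheik, V.~Kaloshin, Y.~Li and A.~Vig, \emph{Spectral rigidity of Liouville tori}, preprint, 2025.

\bibitem{HZ} H.~Hezari and S.~Zelditch, \emph{One can hear the shape of ellipses of small eccentricity}, Ann. of Math. (2) \textbf{196} (2022), 1083--1134.

\bibitem{Huber} H.~Huber, \emph{Zur analytischen Theorie hyperbolischer Raumformen und Bewegungsgruppen}, Math. Ann. \textbf{138} (1959), 1--26.

\bibitem{Klingenberg} W.~Klingenberg, \emph{Lectures on Closed Geodesics}, Springer, 1978.

\bibitem{KV} I.~Koval and A.~Vig, \emph{Silent orbits and cancellations in the wave trace}, preprint, 2024.

\bibitem{LWZ} Y.~Li, Y.~Wu and J.~Zhou, \emph{Shortest closed geodesics on three-dimensional isospectral manifolds}, arXiv:2609.28380.

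\bibitem{MSS} J.~Marx-Kuo, L.~Sarnataro and D.~Stryker, \emph{Index, intersections, and multiplicity of min-max geodesics}, preprint, 2024.

\bibitem{Milnor} J.~Milnor, \emph{Morse Theory}, Princeton University Press, 1963.

\bibitem{Soga} H.~Soga, \emph{Oscillatory integrals with degenerate stationary points and their application to the scattering theory}, Comm. Partial Differential Equations \textbf{6} (1981), 273--287.

\bibitem{Sogge} C.~D. Sogge, \emph{Hangzhou Lectures on Eigenfunctions of the Laplacian}, Princeton University Press, 2014.

\bibitem{Zelditch} S.~Zelditch, \emph{The inverse spectral problem}, Surveys in Differential Geometry IX, International Press, 2004, 401--467.

\end{thebibliography}
\end{document}
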